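\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}

\title{Non-quadraticity of the Erd\H{o}s--Borwein constant and related Lambert series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lambert series $\sum_{k\ge1}1/(p^k-1)$, whose value at $p=2$ is the Erd\H{o}s--Borwein constant. For integer $p$ this number is known to be irrational. We prove that it is not a quadratic irrational either, and that its exponent of approximation by quadratic numbers is finite. The same holds for $\sum_{k\geq 1} 1/(p^k+1)$, and for the sum of the reciprocal Fibonacci numbers over $\mathbb{Q}(\sqrt5)$. We also prove Chowla's irrationality conjecture for the rational bases $p=a/b$ with $\log b/\log a\le 0.57$. The proof uses a determinant of tails of the series. Its entries are not small, but it expands into Cauchy determinants, whose decay offsets the growth of the denominators.
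\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

\subsection{Preface}\label{S1.1}

In 1948 Erd\H{o}s \cite{Erd48} proved that the Lambert series
\begin{equation}\label{Ep}
E(p)=\sum_{k=1}^\infty\frac{1}{p^k-1}
\end{equation}
is irrational for every integer $p\ge2$. The number $E(2)=1.606695\ldots$ is now called the \emph{Erd\H{o}s--Borwein constant}. Chowla \cite{Cho47} conjectured that $E(p)$ is irrational for every rational $p>1$, and one expects all of these numbers to be transcendental. A close relative is the sum $\sum_{k\geq 1} 1/F_k=3.359885\ldots$ of the reciprocal Fibonacci numbers, whose irrationality is due to Andr\'e-Jeannin \cite{AJ89}.

Later work has sharpened these irrationality statements. Borwein \cite{Bor91} used Pad\'e approximation to treat $\sum_{k \geq 1} 1/(p^k-z)$ for rational $z$. Bundschuh and V\"a\"an\"anen \cite{BV94} extended the theory to number fields. They showed that $\sum 1/F_k\notin\mathbb{Q}(\sqrt5)$, and that Chowla's conjecture holds for $p=a/b$ when $\log b/\log a<1/2-1/\pi^2=0.3986\ldots$. Zudilin \cite{Zud04} lowered the bound for the irrationality exponent of $E(p)$ to $2.465$; his approximations correspond to the slightly larger threshold $0.4057$ in Chowla's problem. See \cite{KY26} for recent constructions of Ap\'ery type.

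Much less is known about algebraicity. Lambert series that are values of quasimodular forms are covered by Nesterenko's theorem \cite{Nes96}, but (\ref{Ep}) is not of this kind. For two entire $q$-series, the Tschakaloff function and the $q$-exponential, it is known that the values are not quadratic \cite{Bez98,KRVZ09}. To our knowledge it has remained open whether $E(p)$, for even one integer $p$, or $\sum 1/F_k$ can be a quadratic irrational.

\medskip
\textbf{We prove that none of these numbers is quadratic, and we establish Chowla's conjecture in a range that extends beyond $b=\sqrt a$.}
A related use of Cauchy determinants appears in Dimitrov's work on the stochastic six-vertex model \cite{Dim20}. He has to control a multiple integral containing a cross term that grows too fast for Hadamard's inequality. His remedy is to use the product formula for the Cauchy determinants in the integrand. These decay super-exponentially when the two sets of variables lie at different scales, and they decay further when the variables cluster. In our problem the growing factor is a common denominator of size $e^{cN^3}$, and we offset it by two analogous mechanisms. Determinants have their own history in irrationality proofs, going back to B\'ezivin, and Section \ref{S8} says what we take from it.

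Our results have limits. We do not prove transcendence, and we do not prove Chowla's conjecture in full. In particular the base $3/2$ is not covered.

\subsection{Main result}\label{S1.2}

We write $h(\xi)$ for the absolute logarithmic Weil height of an algebraic number $\xi$, and $F_1=F_2=1$, $F_3=2,\dots$ for the Fibonacci numbers.

\begin{theorem}\label{thmMain}
\begin{enumerate}
\item Let $p$ be an integer with $|p|\ge2$, and let $\vartheta$ be one of the numbers
\[
\sum_{k=1}^\infty\frac1{p^k-1},\qquad \sum_{k=1}^\infty\frac1{p^k+1}.
\]
Then $\vartheta$ is neither rational nor quadratic. More precisely, there is a constant $C>0$ such that
\begin{equation}\label{measure}
|\vartheta-\xi|\ge e^{-C(1+h(\xi))}
\end{equation}
for every $\xi\in\mathbb{C}$ of degree at most $2$ over $\mathbb{Q}$.
\item The number $\vartheta=\sum_{k\ge1}1/F_k$ satisfies (\ref{measure}) for some $C>0$ and every $\xi\in\mathbb{C}$ of degree at most $2$ over $\mathbb{Q}(\sqrt5)$.
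\item Let $p=a/b$, where $a,b$ are coprime integers with $|a|>b\ge1$. If $\log b/\log|a|\le0.57$, then $E(p)$ is irrational. If $\log b/\log|a|\le0.48$, then $\sum_{k\ge1}1/(p^k-z)$ is irrational for every rational $z\notin\{0,p,p^2,\dots\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (3) covers the bases $5/2$, $7/3$ and $8/3$, which lie outside the earlier ranges. With $p=5/2$ and $z=1/2$ it also shows that $\sum_{k\geq 1} 1/(5^k-2^k)$ is irrational. The base $3/2$ would need the threshold $0.631$.
\end{remark}

\begin{remark}
Theorem \ref{thmMain} is deduced in Section \ref{S2.2} from Theorem \ref{thmGen}, which applies over any number field. For example, that theorem shows that $E(\beta)$ does not lie in any extension of $\mathbb{Q}(\beta)$ of degree at most $2$, whenever $\beta$ is a Pisot or Salem number.
\end{remark}

\subsection{Outline}\label{S1.3}

We describe the argument for $E=E(2)$, and put $q=1/2$. The double series
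\[
\sum_{k,l\ge0}q^{kl+ki+lj}
\]
is, up to a power of $q$, a tail of $E=\sum_{k,l\ge1}q^{kl}$. It is therefore a linear function of $E$ whose coefficients are rational functions of $q$. We form an $N\times N$ determinant of these series, replace $E$ by a variable $X$, and clear denominators. The outcome is a polynomial $P_N(X,q)$ with integer coefficients of size $e^{o(N^3)}$, such that
\begin{equation}\label{outline}
|P_N(E,q)|=|q|^{\frac{14}{15}N^3+o(N^3)},\qquad \deg_XP_N\le N,\qquad\deg_qP_N\le 0.402\,N^3 .
\end{equation}
If $E$ were quadratic, the norm of $P_N(E,1/2)$ would be a non-zero rational number of size at most $2^{-\frac{14}{15}N^3+o(N^3)}$, with denominator at most $2^{2\cdot0.402N^3+o(N^3)}$. This is impossible, because $14/15>0.804$.

The entries of the determinant are close to $1$, so Hadamard's inequality gives no decay. To prove (\ref{outline}) we examine the determinant at three kinds of points. For $|q|<1$ and $X=E$ it is a sum of Cauchy determinants with a single dominant term, which gives both its size and its non-vanishing. Near $q=\infty$ it is a different sum of Cauchy determinants, which bounds its degree. These two estimates are proved in Section \ref{S5}. At a root of unity of order $d$ the powers $q^j$ cluster into $d$ groups, which lowers the order of the pole and often turns the pole into a zero. This is the subject of Section \ref{S6}. The expansions are derived in Section \ref{S3}, and the estimates are combined in Section \ref{S4}.

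\section{Values of the $q$-logarithm}\label{S2}

In Section \ref{S2.1} we fix notation. In Section \ref{S2.2} we state the general theorem and derive Theorem \ref{thmMain} from it.

\subsection{Definitions and notation}\label{S2.1}

We write $x_+=\max(x,0)$. Euler's function is $\phi$, and $\Phi_s$ is the $s$-th cyclotomic polynomial. The \emph{length} $\mathcal{L}(P)$ of a polynomial is the sum of the absolute values of its coefficients. The degree of a rational function is the degree of its numerator minus the degree of its denominator.

We use Cauchy's determinant formula in the two forms
\begin{equation}\label{Cauchy}
\det\left[\frac1{y_r-x_s}\right]=\frac{\prod_{r<s}(y_r-y_s)(x_s-x_r)}{\prod_{r,s}(y_r-x_s)},\qquad
\det\left[\frac1{1-y_rx_s}\right]=\frac{\prod_{r<s}(y_s-y_r)(x_s-x_r)}{\prod_{r,s}(1-y_rx_s)}.
\end{equation}

For a number field $\mathbb{K}\subset\mathbb{C}$ we set $D(\mathbb{K})=[\mathbb{K}:\mathbb{Q}]$ if $\mathbb{K}\subset\mathbb{R}$, and $D(\mathbb{K})=[\mathbb{K}:\mathbb{Q}]/2$ otherwise. If $\mathbb{F}\subset \mathbb{C}$ is an extension of $\mathbb{K}$ of degree at most $m$, then $D(\mathbb{F})\le mD(\mathbb{K})$. The next statement is Liouville's inequality, and its proof is recalled in Section \ref{S7}.

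\begin{lemma}\label{Liouville}
Let $\gamma_1,\dots,\gamma_r$ belong to a number field $\mathbb{F}\subset\mathbb{C}$. Let $P\in\mathbb{Z}[X_1,\dots,X_r]$ have degree at most $N_i$ in $X_i$. If $P(\gamma_1,\dots,\gamma_r)\ne0$, then
\[
\log|P(\gamma_1,\dots,\gamma_r)|\ge-D(\mathbb{F})\Big(\log\mathcal{L}(P)+\sum_{i=1}^rN_i\,h(\gamma_i)\Big).
\]
\end{lemma}

\subsection{The general theorem}\label{S2.2}

For complex $q,z$ with $0<|q|<1$ and $zq^k\ne1$ for all $k\ge1$, the \emph{$q$-logarithm} is
\begin{equation}\label{defL}
L(z;q)=\sum_{k=1}^\infty\frac{zq^k}{1-zq^k}.
\end{equation}
If $|zq|<1$, it also equals $\sum_{l\ge1}(zq)^l/(1-q^l)$.

\begin{definition}\label{cases}
We consider four cases, in which $q$ and $z$ depend on a variable $w$. Each case comes with an integer $\sigma$ and a constant $\Lambda$.
\begin{center}
\begin{tabular}{c|c|c|c|c}
case & $q$ & $z$ & $\sigma$ & $\Lambda$\\ \hline
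I & $w$ & $1$ & $1$ & $2.326$\\
II & $w$ & $-1$ & $1$ & $2.129$\\
III & $-w^2$ & $w$ & $2$ & $2.029$\\
IV & $w$ & a second variable & $1$ & $1.926$
\end{tabular}
\end{center}
Complex values of the variables are \emph{admissible} if $0<|w|<1$, $z\ne0$ and $zq^k\ne1$ for all $k\ge1$. In cases I--III the first condition implies the other two.
\end{definition}

\begin{theorem}\label{thmGen}
Fix one of the four cases, and admissible values of $w$ and $z$ in a number field $\mathbb{K}\subset\mathbb{C}$. Put
\[
\lambda=\frac{D(\mathbb{K})\,h(q)}{\log(1/|q|)},
\]
and let $m$ be a positive integer with $m\lambda<\Lambda$. Then there is a constant $C>0$ such that
\[
|L(z;q)-\xi|\ge e^{-C(1+h(\xi))}
\]
for every $\xi\in\mathbb{C}$ of degree at most $m$ over $\mathbb{K}$.
\end{theorem}

The proof is given in Section \ref{S4.2}.

\begin{proof}[Proof of Theorem \ref{thmMain}]
We have $\sum_{k\geq 1} 1/(p^k-z)=z^{-1}L(z;1/p)$. For part (1) take $\mathbb{K}=\mathbb{Q}$ and $q=1/p$, so that $\lambda=1$. Cases I and II then apply with $m=2$.

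For part (2) take $w=(\sqrt5-1)/2$, $q=-w^2$ and $\mathbb{K}=\mathbb{Q}(\sqrt5)$. Since $h(w)=\frac12\log(1/w)$, we again have $\lambda=1$. Binet's formula gives
\[
\sum_{k=1}^\infty\frac1{F_k}=\sqrt5\sum_{l=1}^\infty\frac{w^l}{1-q^l}=\sqrt5\left(\frac w{1-w}+L(w;q)\right).
\]
A fixed affine map defined over $\mathbb{K}$ changes heights by a bounded amount, so case III with $m=2$ gives the claim.

For part (3) take $\mathbb{K}=\mathbb{Q}$, $q=b/a$ and $m=1$. Then $\lambda=(1-\log b/\log|a|)^{-1}$. As $1/0.43<2.326$ and $1/0.52<1.926$, the two claims follow from cases I and IV.
\end{proof}

\section{Determinant formulas}\label{S3}

From now on $n$ is a large integer, and
\[
N=10n,\qquad I=\{n+1,\dots,n+N\},\qquad J=\{1,\dots,N\}.
\]

\begin{definition}\label{defD}
For $i\in I$ and $j\in J$ we define rational functions of $X,z,q$ by $M_{ij}=M'_{ij}-M''_{ij}$, where
\begin{equation}\label{defM}
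M'_{ij}=q^{-ij}\left(X-\sum_{k=1}^{j-1}\frac{zq^k}{1-zq^k}\right),\qquad
M''_{ij}=\sum_{l=1}^{i-1}\frac{z^l\,q^{-(i-l)j}}{1-q^l}.
\end{equation}
We put $D_N=\det[M_{ij}]_{i\in I,j\in J}$. To display the dependence on $X$ we write $M(X)$ and $D_N(X)$.
\end{definition}

The matrix $M$ factors through a Cauchy matrix in two ways.

\begin{lemma}\label{expansions}
\begin{enumerate}
\item For admissible complex $z,q$ and $L=L(z;q)$ we have
\begin{equation}\label{exp0}
M_{ij}(L)=z^i\sum_{k=0}^\infty\frac{q^{ki}}{1-zq^{k+j}}.
\end{equation}
\item Let $X,z,q$ be independent variables, and put $p=1/q$, $x_j=p^j$ and $y_k=zp^k$. In the field of Laurent series $\mathbb{Q}(X,z)((p))$ we have
\begin{equation}\label{expInf}
M_{ij}=\tilde X\,x_j^i+\sum_{k=1}^\infty y_k^i\,\frac{x_j}{y_k-x_j},\qquad\text{where }\ \tilde X=X+\sum_{k=0}^\infty\frac{zp^k}{1-zp^k}.
\end{equation}
\end{enumerate}
\end{lemma}

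\begin{proof}
Both parts rest on the identity
\begin{equation}\label{geom}
\frac y{1-y}-\sum_{l=1}^{i-1}y^l=\frac{y^i}{1-y}.
\end{equation}
Sum it over $y=zq^k$ with $k\ge j$. By (\ref{defL}) and (\ref{defM}) the left side gives $q^{ij}M_{ij}(L)$, and this proves (\ref{exp0}).

For part (2) we expand $-1/(1-q^l)=\sum_{k\ge1}p^{kl}$ and apply (\ref{geom}) with $y=y_k/x_j=zq^{j-k}$. This gives
\[
-M''_{ij}=x_j^i\sum_{k=1}^\infty\sum_{l=1}^{i-1}\Big(\frac{y_k}{x_j}\Big)^l
=x_j^i\sum_{k=1}^\infty\frac{zq^{j-k}}{1-zq^{j-k}}+\sum_{k=1}^\infty y_k^i\,\frac{x_j}{y_k-x_j}.
\]
In the first sum on the right, the terms with $k<j$ cancel the finite sum in $M'_{ij}$. The terms with $k\ge j$ add up to $\tilde X-X$.
\end{proof}

\section{Lower bounds for algebraic approximations}\label{S4}

Section \ref{S4.1} states the estimates we need for $D_N$. Section \ref{S4.2} uses them to prove Theorem \ref{thmGen}. Implied constants may depend on the numerical values of $w$ and $z$, on $\mathbb{K}$ and on $m$. They never depend on $N$ or $\xi$.

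\subsection{The key estimates}\label{S4.1}

The first two propositions concern $|q|<1$ and $q=\infty$. They are proved in Section \ref{S5}.

\begin{proposition}\label{PropSmall}
Fix admissible $z,q$ and put $L=L(z;q)$. There is a constant $C_1>0$ with the following property. If $N$ is large enough and $|\xi-L|\le e^{-C_1N^2}$, then $D_N(\xi)\ne0$ and
\[
\log|D_N(\xi)|=\tfrac{11}{20}N^3\log|q|+O(N^2).
\]
\end{proposition}

\begin{proposition}\label{PropInf}
As a rational function of $q$ over $\mathbb{Q}(X,z)$, the determinant $D_N$ has degree at most $-\frac{643}{4500}N^3+O(N^2)$.
\end{proposition}

To describe the poles at roots of unity we fix one of the cases I--IV. We then regard $D_N$ as a rational function of $w$, with coefficients in $\mathbb{C}(X)$ or, in case IV, in $\mathbb{C}(X,z)$.

\begin{definition}\label{defe}
Let $\omega$ be a root of unity. Let $\zeta$ be the value of $q$ at $w=\omega$, and let $d$ be the order of $\zeta$. We call $\omega$ \emph{resonant} if $zq^k=1$ at $w=\omega$ for some $k\ge1$, and we denote the least such $k$ by $k_0$. Note that $k_0\le d$, and that no root is resonant in case IV. For resonant $\omega$ we put
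\[
e(\omega)=\min\big(N,\,(N-k_0)_++(N+n-d)_+\big)-\sum_{t\ge1}(N-2td)_+,
\]
and for all other $\omega$ we put
\[
e(\omega)=\min\big(N,\,(N-d)_++(N+n-d)_+\big)-\sum_{t\ge1}\big(N-(2t-1)d\big)_+.
\]
\end{definition}

\begin{proposition}\label{PropRoots}
For every root of unity $\omega$ we have $\ord_{w=\omega}D_N\ge-e(\omega)$.
\end{proposition}

The exponent $e(\omega)$ is negative for small $d$, and then the proposition asserts a zero. To add up the exponents we introduce, for $0<\kappa\le1$,
\begin{equation}\label{defTheta}
\Theta(\kappa)=\frac1{\pi^2}\left[\frac1{\kappa^2}+\Big(\frac{11}{10}\Big)^3\Big(1-\frac1{(1+\kappa)^2}\Big)\right].
\end{equation}

\begin{proposition}\label{PropPsi}
The product $\Psi_N(w)=\prod_\omega(w-\omega)^{e(\omega)}$ is finite. It equals $\prod_s\Phi_s(w)^{e_s}$ for integers $e_s$ with $\sum_s|e_s|=O(N^2\log N)$. Its degree is $\sigma\psi N^3+O(N^2\log^2N)$, where
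\begin{align*}
\psi_{\rm I}&=\Theta(1)-\tfrac1{24},\\
\psi_{\rm II}&=\tfrac23\big(\Theta(1)-\tfrac18\big)+\tfrac13\big(\Theta(\tfrac12)-\tfrac1{24}\big),\\
\psi_{\rm III}&=\tfrac56\big(\Theta(1)-\tfrac18\big)+\tfrac1{12}\big(\Theta(\tfrac14)-\tfrac1{24}\big)+\tfrac1{12}\big(\Theta(\tfrac34)-\tfrac1{24}\big),\\
\psi_{\rm IV}&=\Theta(1)-\tfrac18 .
\end{align*}
\end{proposition}

Propositions \ref{PropRoots} and \ref{PropPsi} are proved in Section \ref{S6}. We also need an elementary bound, proved in Section \ref{S7}.

\begin{lemma}\label{cyclo}
If $0<|w|<1$, then $\big|\log|\Phi_s(w)|\big|\le\pi^2/\big(6\log(1/|w|)\big)$ for all $s\ge1$.
\end{lemma}

\subsection{Proof of Theorem \ref{thmGen}}\label{S4.2}

We build an integer polynomial out of $D_N$ in Step 1. Its degree is bounded in Step 2 and its length in Step 3. Step 4 applies Liouville's inequality.

\medskip\noindent\textbf{Step 1.} Put
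\[
B=\sum_{r=1}^N(n+r)r=\tfrac{23}{60}N^3+O(N^2),\qquad \Pi_N=\prod_{j=1}^N\prod_{k=1}^{j-1}(1-zq^k).
\]
Let $\Pi_N^*=1$ in cases I--III and $\Pi_N^*=\Pi_N$ in case IV. We define
\begin{equation}\label{defP}
P_N=q^B\,\Psi_N(w)\,\Pi_N^*\,D_N .
\end{equation}
By (\ref{defM}), $P_N$ is a polynomial in $X$ of degree at most $N$. In case IV it is also a polynomial in $z$ of degree $O(N^2)$. Each coefficient is a rational function of $w$, namely an integer polynomial divided by a product of cyclotomic polynomials and a power of $w$.

These coefficients have no poles at roots of unity, by Proposition \ref{PropRoots}. They have no pole at $w=0$ either. Indeed, $q^{ij}M_{ij}$ is regular there, and by the rearrangement inequality the sum of $ij$ along any bijection from $I$ to $J$ is at most $B$. The denominators are monic, so the coefficients lie in $\mathbb{Z}[w]$. Thus $P_N$ is a polynomial with integer coefficients.

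\medskip\noindent\textbf{Step 2.} For independent $X,z,q$ we can write
\[
\Pi_ND_N=\sum_{r,s}f_{r,s}(q)\,X^rz^s,\qquad 0\le r\le N,\quad 0\le s\le 3N^2 .
\]
By Proposition \ref{PropInf}, each $f_{r,s}$ has degree at most $\deg_q\Pi_N-\frac{643}{4500}N^3+O(N^2)$. In cases I--III we substitute for $q$ and $z$ their expressions in $w$. After this substitution $\Pi_N$ has degree at least $\sigma\deg_q\Pi_N$. Hence in all four cases
\[
\deg_wD_N\le-\sigma\cdot\tfrac{643}{4500}N^3+O(N^2).
\]
We have $\deg_q\Pi_N=\frac16N^3+O(N^2)$ and $\frac{23}{60}-\frac{643}{4500}=\frac{541}{2250}$. Proposition \ref{PropPsi} therefore gives
\begin{equation}\label{degP}
\deg_wP_N\le\sigma\delta N^3+O(N^2\log^2N),
\end{equation}
where $\delta=\frac{541}{2250}+\psi$ in cases I--III and $\delta=\frac{541}{2250}+\psi+\frac16$ in case IV.

To six decimals we have
\[
\Theta(1)=0.202465,\quad\Theta(\tfrac34)=0.270950,\quad\Theta(\tfrac12)=0.480206,\quad\Theta(\tfrac14)=1.669688 .
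\]
It follows that
\[
\delta_{\rm I}<0.40125,\qquad\delta_{\rm II}<0.43827,\qquad\delta_{\rm III}<0.45978,\qquad\delta_{\rm IV}<0.48458 .
\]
Comparing with Definition \ref{cases}, we find in each case that
\begin{equation}\label{ratio}
\Lambda\delta<\tfrac{14}{15}.
\end{equation}

\medskip\noindent\textbf{Step 3.} Let $|X|=1$ and $|w|=\rho:=e^{-1/\sqrt N}$, and in case IV let $|z|=1$. Every denominator $1-zq^k$ or $1-q^l$ in (\ref{defM}) then has modulus at least $1-\rho$, and $|q|^{-ij}\le\rho^{-3N^2}$. So the entries of $M$ are at most $e^{O(N^{3/2})}$ in modulus, and $|D_N|\le e^{O(N^{5/2})}$. We also have $|q^B|\le1$ and $|\Pi_N^*|\le2^{N^2}$. Lemma \ref{cyclo} and Proposition \ref{PropPsi} give $\log|\Psi_N(w)|=O(N^{5/2}\log N)$.

By Cauchy's inequality, a coefficient of $P_N$ is at most $\rho^{-\deg_wP_N}=e^{O(N^{5/2})}$ times the maximum of $|P_N|$ on this torus. The number of coefficients is polynomial in $N$, so
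\begin{equation}\label{lenP}
\log\mathcal{L}(P_N)=O(N^{5/2}\log N).
\end{equation}

\medskip\noindent\textbf{Step 4.} Now give $w$ and $z$ the values in the theorem, and let $\xi$ have degree at most $m$ over $\mathbb{K}$. Suppose that $N$ is large and that
\begin{equation}\label{close}
|\xi-L(z;q)|\le e^{-C_1N^2}.
\end{equation}
By Lemma \ref{cyclo} we have $\log|\Psi_N(w)|=O(N^2\log N)$, and by admissibility $\log|\Pi_N^*|=O(N)$. Since $\frac{11}{20}+\frac{23}{60}=\frac{14}{15}$, Proposition \ref{PropSmall} shows that $P_N$ does not vanish at $X=\xi$, and that
\[
\log|P_N(\xi)|=-\tfrac{14}{15}N^3\log(1/|q|)+O(N^2\log N).
\]
On the other hand, apply Lemma \ref{Liouville} in the field $\mathbb{K}(\xi)$. Using (\ref{degP}), (\ref{lenP}) and $\sigma h(w)=h(q)$, we get
\[
\log|P_N(\xi)|\ge-mD(\mathbb{K})\Big(\delta N^3h(q)+Nh(\xi)+O(N^{5/2}\log N)\Big).
\]
The last two formulas give
\[
\big(\tfrac{14}{15}-m\lambda\delta\big)\log(1/|q|)\,N^3\le mD(\mathbb{K})\,Nh(\xi)+O(N^{5/2}\log N).
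\]
The coefficient of $N^3$ is positive, by (\ref{ratio}) and the hypothesis $m\lambda<\Lambda$. So there is a constant $C_2\ge1$, independent of $\xi$, such that (\ref{close}) fails for every $N\in10\mathbb{Z}$ with $N\ge C_2(1+h(\xi))^{1/2}$. Taking the least such $N$ gives
\[
|\xi-L(z;q)|>\exp\big(-121\,C_1C_2^2\,(1+h(\xi))\big),
\]
as required. \qed

\section{Asymptotic analysis: Part I}\label{S5}

In this section we prove Propositions \ref{PropSmall} and \ref{PropInf}. In both proofs the variables of the Cauchy determinants lie at geometrically separated scales.

\subsection{Proof of Proposition \ref{PropSmall}}\label{S5.1}

Step 1 treats $\xi=L$. Step 2 bounds the inverse of $M(L)$, and Step 3 passes to nearby $\xi$.

\medskip\noindent\textbf{Step 1.} We apply the Cauchy--Binet formula to the absolutely convergent sums (\ref{exp0}):
\begin{equation}\label{CB0}
D_N(L)=\prod_{i\in I}z^i\sum_{0\le k_1<\dots<k_N}T(\vec k),\qquad
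T(\vec k)=\det\big[q^{k_ri}\big]_{i,r}\,\det\left[\frac1{1-zq^{k_r+j}}\right]_{r,j}.
\end{equation}
The first determinant is a Vandermonde determinant, and the second is given by (\ref{Cauchy}). We obtain
\begin{equation}\label{Tk}
T(\vec k)=V\cdot q^{\sum_r(n+1+2(N-r))k_r}\prod_{s=1}^NU_s(\vec k),
\end{equation}
where
\[
V=\prod_{1\le j<j'\le N}(zq^{j'}-zq^j),\qquad
U_s(\vec k)=\frac{\prod_{r<s}(1-q^{k_s-k_r})^2}{\prod_{j=1}^N(1-zq^{k_s+j})}.
\]
In each of the two products defining $U_s$, the exponents of $q$ are distinct positive integers. By admissibility there is therefore a constant $K\ge1$, depending only on $z$ and $q$, such that $K^{-1}\le|U_s(\vec k)|\le K$.

Let $\vec k^0=(0,1,\dots,N-1)$. Write $k_r=r-1+\mu_r$, so that $0\le\mu_1\le\dots\le\mu_N$, and put $|\mu|=\sum_r\mu_r$. Since $U_s$ depends only on $k_1,\dots,k_s$, we have $U_s(\vec k)=U_s(\vec k^0)$ whenever $\mu_s=0$. At most $|\mu|$ indices $s$ remain, so
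\[
\big|T(\vec k)/T(\vec k^0)\big|\le\big(K^2|q|^{n+1}\big)^{|\mu|}.
\]
At most $2^t$ sequences $\mu$ have $|\mu|=t$. As $n\to\infty$ the sum in (\ref{CB0}) is therefore $T(\vec k^0)(1+o(1))$.

Finally, $\log|V|=\frac16N^3\log|q|+O(N^2)$, and at $\vec k^0$ the exponent of $q$ in (\ref{Tk}) is $(\frac1{20}+\frac13)N^3+O(N^2)$. Hence $D_N(L)\neq0$ for large $N$, and
\begin{equation}\label{sizeL}
\log|D_N(L)|=\tfrac{11}{20}N^3\log|q|+O(N^2).
\end{equation}

\medskip\noindent\textbf{Step 2.} Delete one row and one column of $M(L)$, and expand the resulting minor as in (\ref{CB0}), now over $0\le k_1<\dots<k_{N-1}$. The $r$-th largest remaining row index is at least $n+N-r$. By the rearrangement inequality, the first determinant in each term has modulus at most
\[
N!\,|q|^{\sum_r(n+N-r)k_r}.
\]
The $s$-th smallest remaining column index is at least $s$. By (\ref{Cauchy}), the second determinant has modulus at most
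\[
e^{O(N^2)}\,|q|^{\sum_r(N-1-r)k_r}\,|q|^{\sum_s(N-1-s)s}.
\]
Here $r$ and $s$ run from $1$ to $N-1$. We multiply these bounds and sum over $k_r\ge r-1$, independently for each $r$. This shows that the minor has modulus at most $|q|^{\frac{11}{20}N^3}e^{O(N^2)}$. By (\ref{sizeL}) and Cramer's rule, the entries of $M(L)^{-1}$ are at most $e^{O(N^2)}$ in modulus.

\medskip\noindent\textbf{Step 3.} We have $M(\xi)=M(L)+(\xi-L)Q$, where $Q=[q^{-ij}]$ has entries of size $e^{O(N^2)}$. Suppose that $|\xi-L|\le e^{-C_1N^2}$ with $C_1$ large. By Step 2 the matrix $(\xi-L)M(L)^{-1}Q$ then has operator norm at most $1/(2N)$. It follows that $\frac12\le|D_N(\xi)/D_N(L)|\le2$, and (\ref{sizeL}) completes the proof. \qed

\subsection{Proof of Proposition \ref{PropInf}}\label{S5.2}

We work in $\mathbb{Q}(X,z)((p))$ and write $\ord$ for the order in $p=1/q$. We must show that $\ord D_N\ge\frac{643}{4500}N^3-O(N^2)$. Step 1 computes the order of each term in an expansion of $D_N$, and Step 2 bounds these orders from below.

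\medskip\noindent\textbf{Step 1.} Call the elements $x_j$ ($j\in J$) and $y_k$ ($k\ge1$) of Lemma \ref{expansions} \emph{nodes}, with indices $j$ and $k$ respectively. The order of a node is its index. Since $z$ is a variable, the difference of two distinct nodes has order equal to the smaller of their indices.

By (\ref{expInf}), $M$ is the product of the matrix $[\eta^i]$, whose columns are labelled by the nodes $\eta$, and a matrix whose rows are labelled by the nodes. In the second matrix the row $x_j$ is $\tilde X$ times the $j$-th unit vector. The row $y_k$ has entries $x_j/(y_k-x_j)$. The Cauchy--Binet formula gives the $p$-adically convergent expansion
\begin{equation}\label{CBinf}
D_N=\sum_{S,\,R}\pm\,\tilde X^{N-|S|}\,\det\big[\eta^i\big]_{i\in I,\,\eta\in\mathcal{N}}\ \det\left[\frac{x_j}{y_k-x_j}\right]_{k\in R,\,j\in S}.
\end{equation}
The sum is over $S\subset J$ and $R\subset\{1,2,\dots\}$ with $|R|=|S|$, and
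\[
\mathcal{N}=\{x_j:j\in J\setminus S\}\cup\{y_k:k\in R\}.
\]

Fix one term. For $t\ge1$ let $u_t$, $v_t$ and $g_t$ be the numbers of elements of $R$, $S$ and $\mathcal{N}$ with index at least $t$. Put $N_t=(N+1-t)_+$, so that $g_t=u_t+N_t-v_t$. We use the identity $\min(k,j)=\sum_{t\ge1}\mathbf{1}_{k\ge t}\mathbf{1}_{j\ge t}$. It shows that the Vandermonde determinant in (\ref{CBinf}) has order
\[
\sum_{t\ge1}\left[(n+1)g_t+\frac{g_t(g_t-1)}2\right].
\]
By (\ref{Cauchy}), the Cauchy determinant has order
\begin{equation}\label{ordCauchy}
\sum_{t\ge1}\left[v_t+\frac{u_t(u_t-1)}2+\frac{v_t(v_t-1)}2-u_tv_t\right]=\sum_{t\ge1}\frac{(N_t-g_t)(N_t-g_t+1)}2 .
\end{equation}
Since $\ord\tilde X=0$, the whole term has order
\begin{equation}\label{ordTerm}
\sum_{t\ge1}\frac{N_t(N_t+1)}2+\sum_{t\ge1}\big[g_t^2-(N_t-n)g_t\big].
\end{equation}

\medskip\noindent\textbf{Step 2.} The first sum in (\ref{ordTerm}) is at least $N^3/6$. For the second sum put $\tau=t-1$. At most two nodes share an index and $|\mathcal{N}|=N$, so $g_t\ge N-2\tau$.

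If $\tau\le(N+n)/3=\frac{11}{30}N$, then $N_t=N-\tau$ and $N-2\tau\ge(N_t-n)/2$. The function $g\mapsto g^2-(N_t-n)g$ is thus increasing for $g\ge N-2\tau$, and the $t$-th summand is at least $(N-2\tau)(n-\tau)$. For larger $\tau$ we use only $g_t\ge0$, which bounds the summand below by $-\frac14(N-n-\tau)_+^2$.

Comparing sums with integrals, we conclude that every term of (\ref{CBinf}) has order at least $\Omega N^3-O(N^2)$, where
\[
\Omega=\frac16+\int_0^{11/30}(1-2x)\Big(\frac1{10}-x\Big)dx-\frac14\int_{11/30}^{9/10}\Big(\frac9{10}-x\Big)^2dx=\frac{643}{4500}.
\]
This proves the proposition. \qed

\section{Asymptotic analysis: Part II}\label{S6}

In this section we prove Propositions \ref{PropRoots} and \ref{PropPsi}, which deal with roots of unity.

\subsection{Proof of Proposition \ref{PropRoots}}\label{S6.1}

Write $\ord$ for the order at $w=\omega$. Put $\epsilon=1$ if $\omega$ is resonant, and $\epsilon=0$ otherwise. The functions $1-q^l$ and $1-zq^k$ have at most simple zeros at $\omega$. Hence $\ord M'_{ij}\ge-\epsilon$ and $\ord M''_{ij}\ge-1$. We obtain two bounds for $\ord D_N$ in Steps 1 and 2, and combine them in Step 3.

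\medskip\noindent\textbf{Step 1.} The function $M''_{ij}$ can have a pole only if $i>d$. The function $M'_{ij}$ can have one only if $\omega$ is resonant and $j>k_0$. Counting these rows and columns in the permutation expansion of $D_N$, we get
\begin{equation}\label{bound1}
-\ord D_N\le\begin{cases}(N-k_0)_++(N+n-d)_+&\text{if }\epsilon=1,\\ (N+n-d)_+&\text{if }\epsilon=0.\end{cases}
\end{equation}

\medskip\noindent\textbf{Step 2.} Here we use the clustering of the powers of $q$. Assign to the rows and columns the levels
\[
\alpha(i)=\lfloor(i-n-1)/d\rfloor,\qquad\beta(j)=\lfloor(j-1)/d\rfloor .
\]
Replace row $i$ by $\sum_s(-1)^s\binom{\alpha(i)}{s}\,\mathrm{row}(i-sd)$, and column $j$ by $\sum_s(-1)^s\binom{\beta(j)}{s}\,\mathrm{column}(j-sd)$. These operations are triangular with unit diagonal, so they preserve $D_N$. They also commute with each other.

The row operations multiply $M'_{ij}$ by $(1-q^{dj})^{\alpha(i)}$, so its order becomes at least $\alpha(i)-\epsilon$. This bound does not depend on $j$, and so it survives the column operations. In the same way, the column operations multiply the $l$-th term of $M''_{ij}$ by $(1-q^{d(i-l)})^{\beta(j)}$. The order becomes at least $\beta(j)-1$, and this bound survives the row operations. The $(i,j)$ entry of the new matrix therefore has order at least
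\[
\min\big(\alpha(i)+1-\epsilon,\ \beta(j)\big)-1=-1+\sum_{t\ge1}\mathbf{1}_{\alpha(i)\ge t-1+\epsilon}\,\mathbf{1}_{\beta(j)\ge t}.
\]
There are $(N-(t-1+\epsilon)d)_+$ rows with $\alpha(i)\ge t-1+\epsilon$, and $(N-td)_+$ columns with $\beta(j)\ge t$. Any bijection from $I$ to $J$ matches at least $(N-(2t-1+\epsilon)d)_+$ of these rows with such columns. Hence
\begin{equation}\label{bound2}
-\ord D_N\le N-\sum_{t\ge1}\big(N-(2t-1+\epsilon)d\big)_+.
\end{equation}

\medskip\noindent\textbf{Step 3.} Suppose first that $\omega$ is resonant. If $d\le N/2$, then the minimum in Definition \ref{defe} equals $N$ because $k_0\le d$, and $e(\omega)$ is the right side of (\ref{bound2}). If $d>N/2$, then the sum over $t$ vanishes, and $e(\omega)$ is the smaller of the right sides of (\ref{bound1}) and (\ref{bound2}).

Suppose next that $\omega$ is not resonant. If $d\le(N+n)/2$, then the minimum equals $N$, and $e(\omega)$ is the right side of (\ref{bound2}). If $d>(N+n)/2$, then the minimum equals $(N-d)_++(N+n-d)_+$, and the sum over $t$ equals $(N-d)_+$. In this case $e(\omega)$ is the right side of (\ref{bound1}). \qed

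\subsection{Proof of Proposition \ref{PropPsi}}\label{S6.2}

We need the following sums, which are evaluated in Section \ref{S7}.

\begin{lemma}\label{totient}
Let $\mathcal{D}$ be the set of all positive integers, of the even ones, or of those congruent to $2$ modulo $4$. Put $\varrho=1$, $1/3$ or $1/6$ respectively. Uniformly for $Y\ge2$ and $s\ge1/4$,
\[
\sum_{d\in\mathcal{D}}\phi(d)\,(Y-sd)_+=\frac{\varrho\,Y^3}{\pi^2s^2}+O\Big(\frac{Y^2\log Y}{s}\Big).
\]
\end{lemma}

The same formula then holds for the complement of $\mathcal{D}$, with $1-\varrho$ in place of $\varrho$. Step 1 below lists the resonant roots, and Step 2 computes the degree.

\medskip\noindent\textbf{Step 1.} Each primitive $d$-th root of unity $\zeta$ comes from exactly $\sigma$ values of $\omega$. In case I every root is resonant, with $k_0=d$. In case II the resonant roots are those with $d$ even, and $k_0=d/2$.

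In case III we have $\zeta=-\omega^2$. If $\omega\zeta^k=1$, then $\zeta^{2k+1}=-1$. This forces $d\equiv2\pmod4$, and $k\equiv(d-2)/4$ or $k\equiv(3d-2)/4$ modulo $d$. Conversely, let $d\equiv2\pmod 4$. For these two values of $k$, the numbers $\zeta^{-k}$ are the two square roots of $-\zeta$. So both roots $\omega$ above $\zeta$ are resonant. One has $k_0=d/4+O(1)$ and the other has $k_0=3d/4+O(1)$.

In every case $k_0\ge(d-2)/4$, so that $e(\omega)=0$ for $d>4N+2$. The numbers $d$ and $k_0$ are unchanged by Galois conjugation of $\omega$, so $\Psi_N$ is a product of powers of cyclotomic polynomials. Each $d$ accounts for at most two Galois orbits, and $|e(\omega)|\le N+N^2/d$. This gives $\sum_s|e_s|=O(N^2\log N)$.

\medskip\noindent\textbf{Step 2.} For $0<\kappa\le1$ we have
\begin{equation}\label{minid}
\min\big(N,(N-\kappa d)_++(N+n-d)_+\big)=(N-\kappa d)_++(N+n-d)_+-\big(N+n-(1+\kappa)d\big)_+.
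\end{equation}
Indeed, the sum inside the minimum is non-increasing in $d$, and it equals $2N+n-(1+\kappa)d\ge N$ as long as $(1+\kappa)d\le N+n$.

Let $\kappa\ge1/4$, multiply (\ref{minid}) by $\phi(d)$, and sum over one of the sets of Lemma \ref{totient} or over its complement. Since $N+n=\frac{11}{10}N$, the result is $\varrho\,\Theta(\kappa)N^3+O(N^2\log N)$, where $\varrho$ is the constant attached to that set. The sums over $t$ in Definition \ref{defe} involve only $t\le N$. By the same lemma they contribute
\[
\varrho N^3\sum_{t\ge1}\frac1{\pi^2(2t)^2}=\frac{\varrho N^3}{24}\qquad\text{and}\qquad\varrho N^3\sum_{t\ge1}\frac1{\pi^2(2t-1)^2}=\frac{\varrho N^3}{8},
\]
up to errors $O(N^2\log^2N)$. Replacing $k_0$ by $\kappa d$ changes $O(N^2)$ exponents by $O(1)$ each.

Consider a family of roots $\omega$ that contains one root above each $\zeta$ whose order lies in the given set. Up to the errors above, the family contributes $\varrho\,(\Theta(\kappa)-\frac1{24})N^3$ to $\deg\Psi_N$ if it is resonant with $k_0=\kappa d+O(1)$. It contributes $\varrho\,(\Theta(1)-\frac18)N^3$ if it is not resonant. Adding up the families found in Step 1 gives the four stated values of $\sigma\psi$. \qed

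\section{Lemmas from Sections \ref{S2}, \ref{S4} and \ref{S6}}\label{S7}

The three lemmas proved here are standard.

\begin{proof}[Proof of Lemma \ref{Liouville}]
Let $\gamma=P(\gamma_1,\dots,\gamma_r)$. For a place $v$ of $\mathbb{F}$ let $d_v$ be its local degree, and put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise. Then
\[
\log|\gamma|_v\le\epsilon_v\log\mathcal{L}(P)+\sum_iN_i\log\max(1,|\gamma_i|_v),
\]
and the right side is non-negative. Let $v_0$ be the place given by the inclusion $\mathbb{F}\subset\mathbb{C}$. By the product formula,
\[
-d_{v_0}\log|\gamma|=\sum_{v\ne v_0}d_v\log|\gamma|_v\le[\mathbb{F}:\mathbb{Q}]\Big(\log\mathcal{L}(P)+\sum_iN_ih(\gamma_i)\Big).
\]
It remains to note that $D(\mathbb{F})=[\mathbb{F}:\mathbb{Q}]/d_{v_0}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cyclo}]
Write $|w|=e^{-x}$, and let $\mu$ be the M\"obius function. We have $\Phi_s(w)=\pm\prod_{r\mid s}(1-w^r)^{\mu(s/r)}$, so
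\[
\big|\log|\Phi_s(w)|\big|\le-\sum_{r\ge1}\log(1-e^{-rx})=\sum_{k\ge1}\frac1{k(e^{kx}-1)}\le\frac{\pi^2}{6x}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{totient}]
From $\phi(d)=\sum_{rr'=d}\mu(r)r'$ one gets Mertens' estimates
\[
\sum_{d\le x}\phi(d)=\frac{3x^2}{\pi^2}+O\big(x\log(2+x)\big),\qquad
\sum_{d\le x,\ d\text{ odd}}\phi(d)=\frac{2x^2}{\pi^2}+O\big(x\log(2+x)\big).
\]
Since $\phi(2d)=\phi(d)$ for odd $d$, it follows for each of the three sets that
\[
\sum_{d\le x,\ d\in\mathcal{D}}\phi(d)=\frac{3\varrho x^2}{\pi^2}+O\big(x\log(2+x)\big).
\]
Now multiply by $s$ and integrate over $0\le x\le Y/s$.
\end{proof}

\section{Comparison to previous works}\label{S8}

This section is informal, and no proof depends on it.

\subsection{Linear forms and Hankel determinants}\label{S8.1}

The works \cite{Bor91,BV94,Zud04} construct linear forms in $1$ and $L$ whose coefficients are polynomials in $q$. The analogue of our constant $\Lambda$ is the ratio of the order of vanishing at $q=0$ to the degree. For $z=1$ it is $2\pi^2/(\pi^2+2)=1.66\ldots$ in \cite{BV94}, and about $1.68$ in \cite{Zud04}. A regular sequence of linear forms with ratio $\Lambda$ yields the irrationality exponent $\Lambda/(\Lambda-1)$, and no exponent is smaller than $2$. One should therefore not expect linear forms to give $\Lambda>2$. This is the inequality needed both to exclude quadratic numbers and to pass $b=\sqrt a$ in Chowla's problem. Our polynomials have degree $N$ in $X$, and the obstruction does not apply to them.

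Hankel determinants of tails of $q$-series were introduced by B\'ezivin \cite{Bez98}, who proved the non-quadraticity of Tschakaloff values with them. Krattenthaler, Rochev, V\"a\"an\"anen and Zudilin \cite{KRVZ09} found large cyclotomic factors of these determinants and extended the result to the $q$-exponential. The use of difference operators to extract such factors, as in Section \ref{S6.1}, goes back to their paper. The closest work to ours is Zudilin's \cite{Zud16}, see also \cite{Zud17}. It uses Hankel determinants built from Pad\'e approximations to prove the irrationality of a generalized $q$-logarithm.

Determinants are also behind the recent progress on values of the Riemann zeta function, which began with Fauzan's proof that $\zeta(5)$ is irrational \cite{Fau26}; see \cite{Lai26,FLSZ26,Z5}. Lai \cite{Lai26} estimates denominators by grouping poles into residue classes modulo a prime, and Proposition \ref{PropRoots} is a cyclotomic counterpart of that device. What we add is the choice of the determinant $D_N$, its expansion at $q=\infty$, and the exponents of Definition \ref{defe}.

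\subsection{The decay of the Cauchy determinants}\label{S8.2}

In \cite{Dim20} the Cauchy determinants are estimated by their product formula in two regimes, one with widely separated contours and one with clustered variables. Section \ref{S5} corresponds to the first regime, and Step 2 of Section \ref{S6.1} to the second.

The gain is essential here. Suppose that the Cauchy determinants in (\ref{CB0}) and (\ref{CBinf}) were bounded through the sizes of their entries. The constant $11/20$ in Proposition \ref{PropSmall} would fall to $13/60$. The contribution (\ref{ordCauchy}) would be lost, and $643/4500$ would fall to $13/120$. In case I the ratio $\Lambda$ would then be about $1.38$, which is worse than what linear forms give.

The present argument cannot reach cubic numbers, which would require $\Lambda>3$. For a general rational $z$ it gives only $\Lambda=1.926$, so the non-quadraticity of $\sum_{k\geq 1} 1/(2^k-3)$, for instance, remains open.

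\end{document}
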